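\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\Large Tight Bounds for Wireless Connectivity and Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many time slots are needed to strongly connect $n$ wireless nodes in the
plane, in the SINR model with power control? The best bounds known are
$O(\log n)$, due to Halld\'orsson and Mitra, and $O(\log^*\Delta)$, due to
Halld\'orsson and Tonoyan. Here $\Delta$ is the length ratio of a minimum
spanning tree, which is not bounded by any function of $n$.

We determine the worst-case answer up to an additive constant. Every pointset
can be strongly connected in $\log^*\min\{n,\Delta\}+O(1)$ slots, and there are
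$n$ points on the line on which every connected structure needs
$\log^* n-O(1)$ slots. This disproves the conjecture that a logarithmic number
of slots is necessary, and it also rules out a constant number.

More generally, $k$ strongly connected structures can be scheduled in a total
of $\log^* n+O(k)$ slots. By alternating between them, every network can
aggregate data at a constant rate, which a single tree cannot always do.
We also obtain an $O(\log^* n)$-approximation for scheduling $n$ given links
with power control, where the best ratio in terms of $n$ was $O(\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

Before a collection of wireless nodes can act as a network, it needs links
along which any node can reach any other. Since simultaneous transmissions
interfere, the links must take turns. The \emph{connectivity problem} asks for a
strongly connected set of links on $n$ given points, together with transmission
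powers and a schedule that uses few time slots. We study it in the SINR model,
where signals fade with distance and interference from different senders adds up.

Moscibroda and Wattenhofer \cite{MW06} showed that $O(\log^4 n)$ slots always
suffice. After improvements in \cite{MWZ06,M07}, Halld\'orsson and Mitra
\cite{HM12} scheduled a minimum spanning tree (MST) in $O(\log n)$ slots, and
conjectured that connectivity requires that many. Halld\'orsson and Tonoyan
\cite{HT18} later scheduled the MST in $O(\log^*\Delta)$ slots, where $\Delta$ is
the ratio of its longest edge to its shortest. As they point out, this gives
no new bound in terms of $n$. They also showed that $\Omega(\log^*\Delta)$ slots
can be necessary for the MST, which leaves open that a better structure needs
only $O(1)$. The worst case on $n$ points was thus known only to lie between a
constant and $O(\log n)$.

Our main result is that the worst case is
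\[ \log^* n\pm O(1). \]
The upper bound is attained by a deterministic polynomial-time algorithm, which
in fact uses at most $\log^*\min\{n,\Delta\}+O(1)$ slots. The lower bound holds
for every connected structure and all powers, on a finite Cantor set with
$\Delta=O(n^2)$. The physical parameters of the model affect only the additive
term. Our structure is obtained from the MST by moving the endpoints of its
edges. For the MST itself, in any orientation, we prove a bound of $O(\log^* n)$.

A main reason for studying connectivity is its relation to the capacity of
sensor networks, that is, the rate at which a sum or a maximum of the readings
can be delivered to a sink \cite{M07}. Our bounds show that the worst-case
rate of the best single tree is $1/(\log^* n\pm O(1))$. However, the
$\log^* n$ term has to be paid only once: we can schedule $k$ strongly connected
structures in $\log^* n+O(k)$ slots altogether. If different sets of readings
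may use different trees, the worst-case capacity is therefore $\Theta(1)$.
The earlier guarantees were $\Omega(1/\log n)$ \cite{HM12} and
$\Omega(1/\log^*\Delta)$ \cite{HT18}.

The scheduling part of our algorithm applies to arbitrary links. It
approximates the shortest schedule of $n$ given links within a factor of
$O(\log^* n)$.

\paragraph{Outline of the paper.}
Sec.~\ref{sec:model} fixes the model, and Sec.~\ref{sec:related} describes the
earlier work on which we build. Sec.~\ref{sec:conn} contains the algorithm and
the matching lower bound. Aggregation and link scheduling are the subject of
Sec.~\ref{sec:ext}. Three auxiliary lemmas are proved in the appendices.

\section{Model and Preliminaries}
\label{sec:model}

Let $P$ be a set of $n\ge2$ points in the Euclidean plane. We write $d(p,q)$ for
distance and $B(q,\rho)$ for the closed disc of radius $\rho$ around $q$.
A \emph{link} $i=(s_i,r_i)$ consists of a sender and a different receiver, both
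in $P$, and has length $\ell_i=d(s_i,r_i)$. Its two \emph{ends} are the pairs
$(i,s_i)$ and $(i,r_i)$, and we say that the end $(i,p)$ lies at $p$. A linkset
may contain parallel links; these count as different links and are scheduled
separately. The least distance between an endpoint of $i$ and an endpoint of $j$
is denoted $d(i,j)$.

Fix a path loss exponent $\alpha>2$, a threshold $\beta\ge1$ and a noise level
$N\ge0$. A linkset $S$ is \emph{feasible} if there are powers $\pi_i>0$ with
\begin{equation}
\label{eq:sinr}
\frac{\pi_i}{\ell_i^\alpha}\ \ge\
\beta\Bigl(N+\sum_{j\in S\setminus\{i\}}\frac{\pi_j}{d(s_j,r_i)^\alpha}\Bigr)
\qquad\text{for all } i\in S .
\end{equation}
A \emph{schedule} of a linkset $L$ is a sequence of feasible sets, called
\emph{slots}, whose union is $L$. This is the directed model of \cite{HM12}; in
particular, there is no upper limit on power.

Logarithms are in base $2$, and $\log^* x$ is the number of times $\log$ must be
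applied to $x$ to reach a value at most $1$. Hidden constants depend only on
$\alpha$ and $\beta$. Running times count operations on real numbers.

Throughout, $T$ is an MST of $P$, $|e|$ is the length of an edge $e$, and
$\Delta=\max_{e\in T}|e|/\min_{e\in T}|e|$. We use two standard facts. The
\emph{path property} says that every edge on the path in $T$ between $p$ and $q$
has length at most $d(p,q)$. The \emph{covering property} says that, for $t\ge1$,
a disc of radius $t\rho$ can be covered by $O(t^2)$ discs of radius $\rho$.

The next two lemmas are proved in Appendix~\ref{app:b}. The first is a form of
the sparsity of the MST found in \cite{HM12}.

\begin{lemma}
\label{lem:mst}
For every disc of radius $\rho>0$, there are $O(1)$ pairs $(e,u)$ such that
$e\in T$, $|e|\ge\rho$, and $u$ is an endpoint of $e$ in the disc.
\end{lemma}

\begin{lemma}
\label{lem:tower}
Let $b>0$ be a constant, let $y_0$ be a sufficiently large constant, and let
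$y_{a+1}=2^{by_a}$. Then $y_{a+1}\ge2y_a$ and $\log^* y_a=a\pm O(1)$ for all
$a\ge0$.
\end{lemma}

\section{Related Work}
\label{sec:related}

The capacity of random networks was analyzed by Gupta and Kumar \cite{GK00}, and
worst-case analysis in the SINR model began with \cite{MW06}. Kesselheim
\cite{K11} gave a sufficient condition for feasibility that does not mention
powers, and used it to approximate the largest feasible subset of a linkset
within a constant. This yields an $O(\log n)$-approximation for scheduling.
Combined with the sparsity of the MST, it also yields the connectivity bound of
\cite{HM12}. We use both his condition and that sparsity. Connectivity when some
links are unavailable is studied in \cite{HKMT18}.

Closest to this paper is the work of Halld\'orsson and Tonoyan
\cite{HT15,HT18}. They separate two links by an amount that grows slowly with
the ratio of their lengths, color the resulting conflict graph greedily, and
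show that the longer neighbors of a link grow like a tower. This gives an
$O(\log^*\Delta)$-approximation for scheduling. Sec.~\ref{sec:color} follows
their plan with a different notion of conflict. They also prove that conflict
graphs cannot give comparable bounds in terms of $n$ \cite{HT15}, under the
axiom that a conflict depends only on the two links involved. Our conflicts
depend on the surrounding points as well, so that result does not apply.

The lower bounds for the MST in \cite{HM12,HT18} attach a long link to many
scaled copies of a smaller instance, and argue that it cannot share its slots
with all of them. Our lower bound uses the same recursion. What we add is an
instance in which such copies surround \emph{every} point, so that no choice of
links avoids them.

\section{$\log^* n+O(1)$ connectivity in the SINR model}
\label{sec:conn}

An end of a long link can be overwhelmed by short links that are individually
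harmless, if these occur at many different distances from it. Our approach rests
on two observations. First, only distances at which there are points of $P$
matter, and these fall into fewer than $n$ dyadic ranges. Counting only the
occupied ranges replaces $\Delta$ by $n$. Second, each occupied range offers
another point at which the end could have been placed. The ends that are exposed
to the most interference are therefore the ones that we are most free to move
away from each other.

We prove the following two theorems. The connectivity bound is the case $k=1$
of the first.

\begin{theorem}
\label{thm:main}
For every set $P$ of $n$ points in the plane and every integer $k\ge1$,
algorithm \textbf{Connect} finds $k$ strongly connected spanning digraphs
$H_1,\dots,H_k$ on $P$ and schedules their disjoint union in at most
\[ \log^*\min\{n,\Delta\}+O(k) \]
slots. It runs in time polynomial in $n$ and $k$.
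\end{theorem}

\begin{theorem}
\label{thm:mst}
Every orientation of $T$ can be scheduled in $O(\log^* n)$ slots.
\end{theorem}

\begin{algorithm}
\caption{Connect (pointset $P$, integer $k$)}
\begin{algorithmic}[1]
\FOR{each edge $e$ of $T$, in non-increasing order of length}
  \FOR{$a=1,\dots,k$ and both orientations $(u,v)$ of $e$}
    \STATE $s\gets\textbf{Place}(e,u)$; \ $r\gets\textbf{Place}(e,v)$
    \STATE add the link $(s,r)$ to $H_a$
  \ENDFOR
\ENDFOR
\STATE schedule the disjoint union of $H_1,\dots,H_k$ using \textbf{Color}
\end{algorithmic}
\end{algorithm}

We describe \textbf{Color} first, since its analysis shows what \textbf{Place}
has to achieve.

\subsection{Scheduling the links}
\label{sec:color}

Let $L$ be any nonempty linkset on $P$. Order it by non-increasing length,
breaking ties arbitrarily, and write $i\prec j$ if $i$ comes before $j$.

A \emph{scale} of a point $p$ is a number $\sigma\in\{2^z:z\in\mathbb Z\}$ such
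that $\sigma\le d(p,w)<2\sigma$ for some $w\in P$. Let $\Sigma(p)$ be the set of
scales of $p$. The \emph{depth} of an end $(i,p)$ at radius $\rho\ge0$ is
\[ D_i(p,\rho)=1+\bigl|\Sigma(p)\cap(\rho,\ell_i]\bigr| . \]
Let $\Lambda$ be the largest depth of any end at any radius. Since
$|\Sigma(p)|\le n-1$, we have $\Lambda\le n$.

Put $\eps=\alpha-2$ and $c=2/\eps$, and let $K\ge2$ be a constant, to be fixed in
Lemma~\ref{lem:feasible}. Two links $i\prec j$ \textbf{conflict} if they have
ends $(i,p)$ and $(j,q)$ with
\begin{equation}
\label{eq:conflict}
d(p,q)\ \le\ K\cdot D_i\bigl(p,d(p,q)\bigr)^c\cdot\ell_j .
\end{equation}
Algorithm \textbf{Color} goes through $L$ in the order $\prec$ and puts each link
in the first slot that holds no conflicting link.

To see that the slots are feasible, we use Kesselheim's condition in the
following form. Appendix~\ref{app:a} gives the powers and the proof.

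\begin{lemma}[after \cite{K11}]
\label{lem:kess}
Let $\gamma=1/(64\beta^23^\alpha)$. A linkset $S$ is feasible if every end
$(i,p)$ of a link in $S$ satisfies
\begin{equation}
\label{eq:kess}
\sum_{j\in S,\ j\succ i}\ \sum_{q\in\{s_j,r_j\}}
\Bigl(\frac{\ell_j}{d(p,q)}\Bigr)^\alpha\le\gamma .
\end{equation}
Suitable powers can be computed in polynomial time.
\end{lemma}

\begin{lemma}
\label{lem:feasible}
If $K$ is a large enough constant, then every conflict-free set $S\subseteq L$
is feasible.
\end{lemma}

\begin{proof}
In this proof, hidden constants do not depend on $K$. Fix an end $(i,p)$ with
$i\in S$. For $\sigma\in\Sigma(p)$, let $E_\sigma$ be the set of ends $(j,q)$ with
$j\in S$, $j\succ i$ and $\sigma\le d(p,q)<2\sigma$. Links that share a point
conflict, so these sets account for all terms of \eqref{eq:kess}. If
$(j,q)\in E_\sigma$, then $D_i(p,d(p,q))=D_i(p,\sigma)$. As $i$ and $j$ do not
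conflict,
\[ \ell_j\le\lambda_\sigma:=
\min\Bigl\{\ell_i,\ \frac{2\sigma}{K\,D_i(p,\sigma)^c}\Bigr\}\le\sigma . \]

For $\lambda\le\sigma$, consider the ends in $E_\sigma$ whose links have length in
$(\lambda/2,\lambda]$. Any two of them are more than $\lambda/2$ apart, since they
belong either to the same link or to links that do not conflict. They lie in
$B(p,2\sigma)$, so there are $O((\sigma/\lambda)^2)$ of them, and each contributes
at most $(\lambda/\sigma)^\alpha$ to \eqref{eq:kess}. Summing over
$\lambda=\lambda_\sigma,\lambda_\sigma/2,\dots$, we find that $E_\sigma$
contributes $O((\lambda_\sigma/\sigma)^\eps)$.

For the scales $\sigma\le\ell_i$ of $p$, the depths $D_i(p,\sigma)$ are distinct
positive integers. Since $c\eps=2$,
\[ \sum_{\sigma\in\Sigma(p),\ \sigma\le\ell_i}(\lambda_\sigma/\sigma)^\eps
\le(2/K)^\eps\sum_{D\ge1}D^{-2}=O(K^{-\eps}). \]
For the scales $\sigma>\ell_i$ we have
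$\lambda_\sigma/\sigma\le\min\{\ell_i/\sigma,2/K\}\le(2\ell_i/(K\sigma))^{1/2}$, so
a geometric series bounds their contribution by $O(K^{-\eps/2})$. Hence
\eqref{eq:kess} holds when $K$ is large.
\end{proof}

The number of slots depends on how many deep ends can lie close together.
For $x\ge1$, define the \textbf{crowding} $\kappa(x)$ of $L$ as the maximum, over
all discs $B(q,\rho)$ with $\rho>0$, of the number of ends $(i,p)$ with
\[ p\in B(q,\rho),\qquad \ell_i\ge\rho,\qquad D_i(p,\rho)\ge x . \]
The function $\kappa$ is non-increasing. For $x=1$ the last condition is void,
and $\kappa(1)\ge1$.

Define $x_{a+1}=2^{x_a/(2c)}$, where the constant $x_0$ is large enough for
Lemma~\ref{lem:tower} and is at least $\max\{8,\,2(2+c+\log K)\}$. Let $A$ be the
number of indices $a\ge0$ with $x_a<\Lambda$. By Lemma~\ref{lem:tower},
\begin{equation}
\label{eq:A}
A\le\log^*\Lambda+O(1)\qquad\text{and}\qquad x_a\ge8\cdot2^a\ge6a+8 .
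\end{equation}

\begin{lemma}
\label{lem:count}
\textbf{Color} uses at most $O(\kappa(1))+\sum_{a=0}^{A-1}\kappa(x_a)$ slots.
\end{lemma}

\begin{proof}
It suffices to bound, for each link $j$, the number of links $i\prec j$ that
conflict with it. For each such $i$, choose ends $(i,p)$ and $(j,q)$ satisfying
\eqref{eq:conflict}, and write $\delta=d(p,q)$. Let $u_a=K(2x_a)^c$. This sequence
increases to infinity, and by the choice of $x_0$,
\begin{equation}
\label{eq:u}
1+\log(2u_{a+1})=2+c+\log K+x_a/2\le x_a .
\end{equation}

If $\delta\le u_0\ell_j$, then $p\in B(s_j,(u_0+1)\ell_j)$ and $\ell_i\ge\ell_j$. By
the covering property, there are $O(\kappa(1))$ such links $i$.

Otherwise $u_a\ell_j<\delta\le u_{a+1}\ell_j$ for some $a\ge0$. Then
\eqref{eq:conflict} gives $D_i(p,\delta)>2x_a$, and in particular $a<A$. Put
$\rho=2u_{a+1}\ell_j$, so that $p\in B(s_j,\rho)$. Since $\delta\ge\ell_j$,
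\eqref{eq:u} shows that $(\delta,\rho]$ contains at most $x_a$ powers of two.
Therefore $D_i(p,\rho)>x_a$. A depth greater than $1$ also implies
$\ell_i>\rho$. The disc $B(s_j,\rho)$ depends only on $j$ and $a$, so at most
$\kappa(x_a)$ links $i$ correspond to this value of $a$.
\end{proof}

In particular, \textbf{Color} uses $O(\kappa(1)\log^* n)$ slots. For an
orientation of $T$, Lemma~\ref{lem:mst} says that $\kappa(1)=O(1)$, and
Theorem~\ref{thm:mst} follows.

\subsection{Choosing the links}

To prove Theorem~\ref{thm:main}, we need the crowding to fall to $1$ as the depth
grows. Procedure \textbf{Place} achieves this by repeatedly moving the new end
into the emptier of two disjoint discs. An end counts as \emph{placed} as soon as
its call returns.

\begin{algorithm}
\caption{Place (edge $e$ of $T$, endpoint $u$ of $e$)}
\begin{algorithmic}[1]
\STATE $z_0\gets u$; \ $R_0\gets|e|/4$
\FOR{$t=0,1,2,\dots$}
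  \STATE let $y$ be a point of $P\cap B(z_t,R_t/2)$ farthest from $z_t$
  \STATE \textbf{if} $y=z_t$ \textbf{then return} $z_t$
  \STATE $R_{t+1}\gets d(z_t,y)/3$
  \STATE choose $z_{t+1}\in\{z_t,y\}$ to minimize the number of placed ends in
         $B(z_{t+1},R_{t+1})$
\ENDFOR
\end{algorithmic}
\end{algorithm}

If the call returns in iteration $\tau$, we set $R_t=0$ for $t>\tau$. Every end
thus has its own non-increasing sequence of radii $R_0,R_1,\dots$. We call $|e|$
the \emph{weight} of the end.

\begin{lemma}
\label{lem:place}
$\textbf{Place}(e,u)$ returns a point $p$ in some iteration $\tau<n$. Moreover,
$d(p,u)\le|e|/6$, and the following hold for $0\le t\le\tau$.
\begin{enumerate}
\item[(a)] If $B(u,R_0)$ contains $w$ previously placed ends, then $B(p,R_t/3)$
contains at most $2^{-t}w$ of them.
\item[(b)] No point of $P$ has distance from $p$ in the interval
$(7R_{t+1},R_t/4]$.
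\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_t=B(z_t,R_t)$. Since $R_{t+1}\le R_t/6$, both candidates for $B_{t+1}$ lie
in $B(z_t,2R_t/3)$. They are disjoint, and each contains a point of $P$. Thus
$B_{t+1}$ contains fewer points of $P$ than $B_t$, and at most half as many placed
ends. This gives $\tau<n$. As $p=z_\tau$, we also have $p\in B(z_t,2R_t/3)$ for all
$t\le\tau$. For $t=0$ this says $d(p,u)\le|e|/6$. In general it gives
$B(p,R_t/3)\subseteq B_t$, which proves (a).

For $t=\tau$, (b) follows from the stopping rule. For $t<\tau$ we have
$d(p,z_t)\le R_{t+1}+d(z_{t+1},z_t)\le4R_{t+1}$. If $v\in P$ had
$7R_{t+1}<d(p,v)\le R_t/4$, then
\[ 3R_{t+1}<d(z_t,v)<2d(p,v)\le R_t/2 . \]
But the farthest point $y$ in iteration $t$ has $d(z_t,y)=3R_{t+1}$, a
contradiction.
\end{proof}

It follows that a link created for $e$ has length between $2|e|/3$ and $4|e|/3$.

\begin{lemma}
\label{lem:connected}
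Each $H_a$ is strongly connected.
\end{lemma}

\begin{proof}
We show that the endpoints of each edge $e=\{u,v\}$ of $T$ reach each other in
$H_a$, by induction on the edges in order of increasing length. The digraph $H_a$
has a link $(s,r)$ with $d(u,s),d(r,v)\le|e|/6$. By the path property, the paths in
$T$ from $u$ to $s$ and from $r$ to $v$ use only edges strictly shorter than $e$.
By induction, $u$ reaches $s$ and $r$ reaches $v$, so $u$ reaches $v$. The other
direction is symmetric.
\end{proof}

The main step is the bound on crowding.

\begin{lemma}
\label{lem:crowd}
The disjoint union of $H_1,\dots,H_k$ has $\kappa(1)=O(k)$, and
$\kappa(6a+8)\le1+O(k)\cdot2^{-a}$ for every integer $a\ge0$.
\end{lemma}

\begin{proof}
Let $M$ be the maximum, over all discs $B(q,\rho)$ with $\rho>0$, of the number of
ends in the disc that have weight at least $\rho$. We first show:
\begin{equation}
\label{eq:halve}
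\text{every disc $B(q,\rho)$ contains at most $1+2^{-a}M$ ends with $R_a\ge6\rho$.}
\end{equation}
Consider the last of these ends to be placed, and say that it lies at $p$. All
ends placed before it have weight at least its $R_0$, so at most $M$ of them lie
in its initial disc. Also $B(q,\rho)\subseteq B(p,2\rho)\subseteq B(p,R_a/3)$. Now
\eqref{eq:halve} follows from Lemma~\ref{lem:place}(a).

\smallskip
\emph{Bounding $M$.} Take a disc $B(q,\rho)$ that contains $M$ ends of weight at
least $\rho$. By \eqref{eq:halve}, at most $1+M/2$ of them have $R_1\ge6\rho$. Let
$E$ be the set of the others; we claim that $|E|=O(k)$. If $E$ is nonempty, choose
an end in $E$ of largest weight $W$, and say that it lies at $p$. By
Lemma~\ref{lem:place}(b) with $t=0$, no point of $P$ has distance from $p$ in
$(42\rho,W/16]$.

Consider any end in $E$, created by $\textbf{Place}(e,u)$ with $e=\{u,v\}$. Then
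$\rho\le|e|\le W$ and $d(p,u)\le2\rho+|e|/6$. There are two cases.
\begin{itemize}
\item If $|e|\le60\rho$, then $u\in B(p,12\rho)$ and $|e|\ge\rho$.
\item If $|e|>60\rho$, then $d(p,u)<|e|/5$, so
$48\rho<\frac45|e|<d(p,v)<\frac65|e|$. This forces $d(p,v)>W/16$. Hence
$u\in B(p,W/5)$ and $|e|\ge W/20$.
\end{itemize}
By Lemma~\ref{lem:mst} and the covering property, each case allows $O(1)$ pairs
$(e,u)$. Each pair creates $2k$ ends, so $|E|=O(k)$. Thus $M\le1+M/2+O(k)$, that
is, $M=O(k)$.

An end of a link of length at least $\rho$ has weight at least $3\rho/4$. The
covering property therefore gives $\kappa(1)=O(M)=O(k)$.

\smallskip
\emph{Deep ends.} By \eqref{eq:halve}, it remains to show that an end $(i,p)$ with
$R_a<6\rho$ has $D_i(p,\rho)\le6a+7$. Let $\sigma\in\Sigma(p)\cap(\rho,\ell_i]$, and
take $v\in P$ with $\sigma\le d(p,v)<2\sigma$. Let $t$ be the least index with
$d(p,v)>R_t/4$. Then
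\[ R_t/8<\sigma\le7R_t . \]
The upper bound follows from $\ell_i\le16R_0/3$ if $t=0$, and from
Lemma~\ref{lem:place}(b) for the index $t-1$ otherwise. An interval whose
endpoints have ratio less than $64$ contains at most six powers of two. So at
most $6a$ of the scales $\sigma$ have $t<a$. Those with $t\ge a$ lie in
$(\rho,42\rho)$, and there are at most six of them. Hence $D_i(p,\rho)\le1+6a+6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The digraphs are strongly connected by Lemma~\ref{lem:connected}, and the slots
are feasible by Lemma~\ref{lem:feasible}. By Lemmas~\ref{lem:count} and
\ref{lem:crowd} and by \eqref{eq:A}, the number of slots is at most
\[ O(k)+\sum_{a=0}^{A-1}\bigl(1+O(k)2^{-a}\bigr)=A+O(k)\le\log^*\Lambda+O(k). \]
We know that $\Lambda\le n$. Let $\delta$ be the least distance in $P$, which is
also the length of the shortest edge of $T$. Every scale counted in a depth lies
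in $(\delta/2,2\Delta\delta]$, so $\Lambda\le4+\log\Delta$ as well. Finally, there
are $2k(n-1)$ links, and every step takes polynomial time.
\end{proof}

\noindent\textbf{Remark.} Conflicts do not distinguish senders from receivers. A
slot therefore stays feasible, with new powers, when any of its links are
reversed. Acknowledgements can thus be sent in a second pass through the schedule.

\subsection{A matching lower bound}

We now show that no choice of links and powers saves more than an additive
constant. The bound needs only weak connectivity, that is, connectivity when
directions are ignored. With an eye to aggregation, we also allow links to be
repeated. Let $C_n$ consist of the $n$ smallest non-negative integers whose
ternary digits are all $0$ or $2$, viewed as points on a line. This set has
$\Delta=O(n^2)$.

\begin{theorem}
\label{thm:lower}
Let $L$ be a weakly connected spanning linkset on $C_n$, and let $m\ge1$ be an
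integer. A schedule in which every link of $L$ appears at least $m$ times has at
least $m(\log^* n-O(1))$ slots.
\end{theorem}

We need a necessary condition for feasibility. It comes from the familiar device
of multiplying the relative interferences of two links on each other, so that the
powers cancel; see \cite{HM12}, and \cite{HT15} for a similar condition.

\begin{lemma}
\label{lem:nec}
If $S$ is feasible and $i\in S$, then
\[ \sum_{j\in S\setminus\{i\}}
\Bigl(1+\frac{d(i,j)}{\ell_i}\Bigr)^{-\alpha}
\Bigl(1+\frac{d(i,j)}{\ell_j}\Bigr)^{-\alpha}\le1 . \]
\end{lemma}

\begin{proof}
Let $a_{ji}=\pi_j\ell_i^\alpha/(\pi_i\,d(s_j,r_i)^\alpha)$. By \eqref{eq:sinr},
$\sum_{j\ne i}a_{ji}\le1$, and $a_{ij}\le1$ for each $j\ne i$. Hence
\[ \sum_{j\ne i}\Bigl(\frac{\ell_i\ell_j}{d(s_j,r_i)\,d(s_i,r_j)}\Bigr)^\alpha
=\sum_{j\ne i}a_{ji}a_{ij}\le1 . \]
It remains to see that $d(s_j,r_i)\,d(s_i,r_j)\le(\ell_i+\delta)(\ell_j+\delta)$,
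where $\delta=d(i,j)$. If $\delta$ is attained by the two senders or by the two
receivers, apply the triangle inequality to each factor. Otherwise, one factor
equals $\delta$ and the other is at most $\ell_i+\ell_j+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h$ be the integer with $2^h<n\le2^{h+1}$. For $0\le g\le h$, split the first
$2^h$ points of $C_n$ into consecutive blocks of $2^g$ points, which we call
\emph{cells of height $g$}. The points of such a cell agree in all but their last
$g$ ternary digits. Its diameter is therefore less than $3^g$, and its distance
from the rest of $C_n$ is more than $3^g$. A cell of positive height is the union
of two cells of the next lower height.

Every cell $Y$ is a proper subset of $C_n$, so we can fix a link $i(Y)\in L$ with
exactly one endpoint in $Y$. If $Y$ has height $g$, this link is longer than $3^g$.
For each link $i$, fix a set $F(i)$ of exactly $m$ slots in which it appears. For a
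cell $X$ of height $H\ge g$, let $U(X,g)$ be the union of the sets $F(i(Y))$ over
all cells $Y\subseteq X$ of height at least $H-g$. Define
\[ g_0=0,\qquad Q_t=(8\cdot3^{g_t})^\alpha,\qquad
J_t=\lceil2^{t+2}Q_t\rceil,\qquad g_{t+1}=g_t+J_t . \]

\begin{claim}
If $X$ has height at least $g_t$, then $|U(X,g_t)|\ge m(t+2^{-t})$.
\end{claim}

For $t=0$ this holds because $U(X,0)=F(i(X))$. Assume it for $t$, and let $X$ have
height $H\ge g_{t+1}$. Let $i=i(X)$, and let $p$ be the endpoint of $i$ in $X$. For
$b=1,\dots,J_t$, take the cell of height $H-b+1$ that contains $p$, and let $X_b$ be
the half of it that does not contain $p$. The cells $X_b$ are disjoint, have height
$H-b\ge g_t$, and contain no endpoint of $i$. The set $U(X,g_{t+1})$ contains
$F(i)$ and all the sets $U(X_b,g_t)$.

Fix a slot in $F(i)$. If it belongs to $U(X_b,g_t)$, then it contains a link $j$
with an endpoint in $X_b$ and with $\ell_j>3^{H-b-g_t}$. Such a link differs from
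$i$, and $d(i,j)<3^{H-b+1}\le3^H<\ell_i$. Thus
\[ \Bigl(1+\frac{d(i,j)}{\ell_i}\Bigr)\Bigl(1+\frac{d(i,j)}{\ell_j}\Bigr)
\le2(1+3^{g_t+1})\le8\cdot3^{g_t} . \]
By Lemma~\ref{lem:nec}, the slot contains at most $Q_t$ links $j\ne i$ that satisfy
this inequality. Each has endpoints in at most two of the cells $X_b$. So the slot
belongs to at most $2Q_t$ of the sets $U(X_b,g_t)$.

Summing over the $m$ slots in $F(i)$ and averaging over $b$, we find an index $b$
with $|F(i)\cap U(X_b,g_t)|\le2mQ_t/J_t\le m2^{-t-1}$. By induction,
\[ |U(X,g_{t+1})|\ge m+m(t+2^{-t})-m2^{-t-1}=m\bigl(t+1+2^{-(t+1)}\bigr), \]
which proves the claim.

Since $t\le g_t$, we have $g_{t+1}+1\le2^{O(g_t+1)}$. Comparison with the sequence
of Lemma~\ref{lem:tower} gives $\log^* g_t\le t+O(1)$. Let $t$ be largest with
$g_t\le h$. Then $g_{t+1}>h$, so $t\ge\log^* n-O(1)$. The claim, applied to the cell
of height $h$, shows that the schedule has at least $mt$ slots.
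\end{proof}

\section{Extensions to capacity and link scheduling}
\label{sec:ext}

\subsection{Aggregation at constant rate}

Each node has a stream of readings, and the $f$th \emph{frame} consists of the
$f$th reading of every node. A given sink must learn the aggregate of each frame
under a commutative and associative operation. As in \cite{M07,HM12,HT18}, a
message carries one partial aggregate of one frame. The \emph{rate} is the
long-run number of frames completed per slot.

\begin{theorem}
\label{thm:rate}
For every pointset in the plane and every sink, aggregation is possible at rate
$\Omega(1)$, and not at a rate above $O(1)$. If all frames must use the same tree,
then the best rate that can be guaranteed on $n$ points is $1/(\log^* n\pm O(1))$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main}, and choose in each $H_a$ a spanning tree $T_a$
directed towards the sink. Repeat the schedule periodically, and deal the frames
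to $T_1,\dots,T_k$ in turn. A node that is $h\ge1$ hops from the sink in $T_a$ sends
its partial aggregate for the $f$th frame of $T_a$ in period $f+n-h$. It can do so,
because its children sent theirs in the previous period. After the first $n$
periods, $k$ frames are completed in each period. The rate is therefore at least
\[ \frac{k}{\log^* n+O(k)} , \]
which is $\Omega(1)$ for $k=\log^* n$. Conversely, by Lemma~\ref{lem:nec}, the sink
receives at most two messages in a slot.

The choice $k=1$ gives rate $1/(\log^* n+O(1))$ on a single tree. Completing $m$
frames on a single tree uses each of its links at least $m$ times. On $C_n$ this
takes $m(\log^* n-O(1))$ slots, by Theorem~\ref{thm:lower}.
\end{proof}

In \cite{HT18}, the rate of a schedule is defined as the least frequency of any
link that it uses. Theorem~\ref{thm:lower} applies to that definition too, and the
worst-case optimum is then again $1/(\log^* n\pm O(1))$. Constant throughput is
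possible because a link need not carry every frame.

\subsection{Scheduling arbitrary links}

In the \emph{scheduling problem}, the links are given, and the task is to
partition them into the fewest feasible sets.

\begin{theorem}
\textbf{Color} is an $O(\log^* n)$-approximation algorithm for scheduling $n$ links
in the plane with power control.
\end{theorem}

\begin{proof}
Let $P$ be the set of the at most $2n$ endpoints, and let $\chi$ be the optimal
number of slots. Two links of length at least $\rho$ with ends in a common disc of
radius $\rho$ have $d(i,j)\le2\rho$. By Lemma~\ref{lem:nec}, a feasible set contains
at most $1+9^\alpha$ such links for any given disc. Hence $\kappa(1)=O(\chi)$. By
Lemmas~\ref{lem:feasible} and \ref{lem:count}, \textbf{Color} produces
$O(\chi\log^* n)$ feasible slots.
\end{proof}

\section{Conclusion}

In the worst case, connecting $n$ points in the SINR model takes
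$\log^* n\pm O(1)$ slots, and the aggregation capacity is a constant. We do not know
whether the scheduling problem has a constant-factor approximation. It would also
be interesting to combine constant rate with logarithmic latency, as our trees may
be deep.

\begin{thebibliography}{9}

\bibitem{GK00}
P.~Gupta and P.~R. Kumar.
The capacity of wireless networks.
\emph{IEEE Trans. Inform. Theory}, 46(2):388--404, 2000.

\bibitem{HKMT18}
M.~M. Halld\'orsson, G.~Kortsarz, P.~Mitra, and T.~Tonoyan.
Spanning trees with edge conflicts and wireless connectivity.
In \emph{ICALP}, 2018. arXiv:1803.04578.

\bibitem{HM12}
M.~M. Halld\'orsson and P.~Mitra.
Wireless connectivity and capacity.
In \emph{SODA}, 2012. arXiv:1110.0938.

\bibitem{HT15}
M.~M. Halld\'orsson and T.~Tonoyan.
How well can graphs represent wireless interference?
In \emph{STOC}, 2015. arXiv:1411.1263.

\bibitem{HT18}
M.~M. Halld\'orsson and T.~Tonoyan.
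Wireless aggregation at nearly constant rate.
In \emph{ICDCS}, 2018. arXiv:1712.03053.

\bibitem{K11}
T.~Kesselheim.
A constant-factor approximation for wireless capacity maximization with power
control in the SINR model.
In \emph{SODA}, 2011. arXiv:1007.1611.

\bibitem{M07}
T.~Moscibroda.
The worst-case capacity of wireless sensor networks.
In \emph{IPSN}, 2007.

\bibitem{MW06}
T.~Moscibroda and R.~Wattenhofer.
The complexity of connectivity in wireless networks.
In \emph{INFOCOM}, 2006.

\bibitem{MWZ06}
T.~Moscibroda, R.~Wattenhofer, and A.~Zollinger.
Topology control meets SINR: the scheduling complexity of arbitrary topologies.
In \emph{MobiHoc}, 2006.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:kess}: The power assignment}
\label{app:a}

The assignment and the argument are Kesselheim's \cite{K11}. We repeat them to
account for our constant and our treatment of ties.

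\begin{proof}
By \eqref{eq:kess}, no two links of $S$ share a point. Number the links
$1,2,\dots$ in the order $\prec$, and set
\[ \pi_1=1,\qquad
\pi_j=4\beta\,\ell_j^\alpha\sum_{h<j}\frac{\pi_h}{d(s_h,r_j)^\alpha}\quad(j>1). \]
Fix a link $i$. Let $Z=\pi_i/\ell_i^\alpha$ be its signal, and let $I^-$ and $I^+$ be
the interference at $r_i$ from earlier and from later links, respectively. By
construction, $I^-\le Z/(4\beta)$ and
\[ I^+=4\beta\sum_h\pi_h\sum_{j>\max\{h,i\}}
\frac{\ell_j^\alpha}{d(s_h,r_j)^\alpha\,d(s_j,r_i)^\alpha} . \]
In each term, both distances in the denominator are at least $\ell_j$, by
\eqref{eq:kess}. By the triangle inequality, the larger of them is at least
$d(s_h,r_i)/3$. The term is thus at most
\[ \frac{3^\alpha}{d(s_h,r_i)^\alpha}
\Bigl(\frac{\ell_j^\alpha}{d(s_h,r_j)^\alpha}
+\frac{\ell_j^\alpha}{d(s_j,r_i)^\alpha}\Bigr). \]
Applying \eqref{eq:kess} to the ends $(h,s_h)$ and $(i,r_i)$, we get
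\[ I^+\le8\beta3^\alpha\gamma\sum_h\frac{\pi_h}{d(s_h,r_i)^\alpha}
=\frac{I^-+Z+I^+}{8\beta} . \]
Since $\beta\ge1$, it follows that $I^+\le5Z/(28\beta)$, and so
$I^-+I^+\le Z/(2\beta)$. Multiplying all powers by a common factor preserves this
inequality. A large enough factor also gives $N\le Z/(2\beta)$ for every link, and
then \eqref{eq:sinr} holds.
\end{proof}

\section{Proofs of Lemmas \ref{lem:mst} and \ref{lem:tower}: Sparsity and towers}
\label{app:b}

\begin{proof}[Proof of Lemma~\ref{lem:mst}]
The disc can be covered by $36$ squares of side $\rho/3$, each of diameter less
than $\rho/2$. We show that each square accounts for at most $12$ pairs. Take two
different pairs $(e,u)$ and $(e',u')$ with $u,u'$ in the same square. Write
$e=\{u,v\}$ and $e'=\{u',v'\}$, and assume $|e|\ge|e'|\ge\rho$. Then $e\ne e'$. By
the path property, neither edge lies on the path in $T$ from $u$ to $u'$. The path
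in $T$ from $v$ to $v'$ therefore contains $e$, and so $d(v,v')\ge|e|$. If $\theta$
is the angle between the vectors $v-u$ and $v'-u'$, then
\[ |e|\le d(v,v')\le\|(v-u)-(v'-u')\|+\rho/2
\le|e|-|e'|+\theta|e'|+\rho/2 . \]
Hence $\theta\ge1/2$. At most $\lfloor4\pi\rfloor=12$ directions have pairwise angles
this large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
Let $y_0$ be so large that every $y\ge y_0$ satisfies $2^{by}\ge\max\{2y,2b\}$ and
$2^{by/2}\ge2/b$. Then $y_{a+1}\ge2y_a$. Put $v_a=by_a/2$ and $w_a=2by_a$. We have
\[ v_{a+1}=\tfrac b2\,2^{2v_a}\ge2^{v_a}
\qquad\text{and}\qquad
w_{a+1}=2b\,2^{w_a/2}\le2^{w_a} . \]
Thus $\log^* v_a\ge a-O(1)$ and $\log^* w_a\le a+O(1)$. A constant factor in the
argument changes $\log^*$ by $O(1)$, and the lemma follows.
\end{proof}

\end{document}
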